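\documentclass[a4paper,12pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathcal T}
\DeclareMathOperator{\ind}{ind}

\title{A second minimal two-sphere in manifolds with PIC1 curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every closed Riemannian manifold of dimension $n\geq 3$ which satisfies the curvature condition PIC1 contains two branched minimal two-spheres with distinct images. The metric is not assumed to be generic or pinched. In particular the result holds for all strictly $1/4$-pinched manifolds and for all closed hypersurfaces of $\R^{n+1}$ with positive principal curvatures. In the simply connected case we also show that either some minimal two-sphere has area less than the width $W$, or at least $n-1$ of them have area in $[W,2W)$.
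\end{abstract}

\section{Introduction}

Minimal two-spheres of arbitrary codimension became a tool of Riemannian geometry with the theorem of Sacks and Uhlenbeck \cite{SU}, which provides one in every closed manifold whose universal cover is not contractible. Micallef and Moore \cite{MM} derived their sphere theorem from an estimate of its Morse index. The number of such spheres has mostly been studied in dimension three, where Yau \cite[problem 89]{Yau} asked for four embedded ones in every Riemannian $S^3$. Simon and Smith \cite{Smith} found the first. A second one was found by White \cite{White} when the Ricci curvature is positive, and by Haslhofer and Ketover \cite{HK} when the metric is generic. Wang and Zhou obtained four under either assumption \cite{WZ1} and two for every metric \cite{WZ2}, and the recent preprints \cite{Four,Yau89} address the full problem. These proofs are confined to hypersurfaces. The purpose of this paper is to produce a second minimal two-sphere in every dimension, under a curvature condition which reduces to White's when $n=3$.

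\medskip

Let $(M^n,g)$ be a closed connected Riemannian manifold, isometrically embedded in $\R^N$, and let $\Pi$ be the nearest point projection onto $M$. We denote by $S^2$ the unit sphere, by $B_r(p)$ its geodesic balls and by $D^m$ the closed unit ball of $\R^m$. Homology and cohomology are taken with coefficients in $\Z_2$. We set
\[
X=C^0\cap W^{1,2}(S^2,M),\qquad E(u)=\frac12\int_{S^2}|du|^2,\qquad X^t=\{u\in X: E(u)<t\},
\]
and we identify $M$ with the set of constant maps.

A \emph{harmonic sphere} is a non-constant harmonic map $S^2\to M$. It is a conformal branched minimal immersion, and the number
\[
e=\inf\{E(u): u \text{ is a harmonic sphere}\}
\]
is positive \cite{SU}. A \emph{minimal two-sphere} is the image $\Sigma$ of a harmonic sphere, and its area $|\Sigma|$ is its Hausdorff measure. Minimal two-spheres are therefore counted as subsets of $M$, and a branched minimal projective plane counts as one of them. Their parametrizations are described by the fundamental theorem of branched immersions.

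\begin{theorem}[\cite{GOR}, and \cite{Gulliver} for the non-orientable case]\label{factor}
For every minimal two-sphere $\Sigma$ there is a harmonic sphere $u_\Sigma$ such that the harmonic spheres with image $\Sigma$ are the maps $u_\Sigma\circ\varphi$, where $\varphi:S^2\to S^2$ is non-constant and holomorphic or antiholomorphic. Moreover one of the following holds.
\begin{enumerate}
\item The map $u_\Sigma$ is injective outside a null set, and $E(u_\Sigma)=|\Sigma|$.
\item The map $u_\Sigma$ is even, that is $u_\Sigma(-x)=u_\Sigma(x)$, and $E(u_\Sigma)=2|\Sigma|$.
\end{enumerate}
\end{theorem}

The variational theory of $E$ goes through the functionals
\[
E_\alpha(u)=\frac12\int_{S^2}\big((1+|du|^2)^\alpha-1\big)\geq E(u),\qquad u\in W^{1,2\alpha}(S^2,M),
\]
where $\alpha>1$ is close to $1$. We shall use the following facts.

\begin{theorem}[\cite{SU} for the first two points; \cite{Uhl,MM,MooreBook} for the third]\label{alpha}\mbox{}
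\begin{enumerate}
\item $E_\alpha$ is of class $C^2$ and satisfies the Palais--Smale condition. Its critical points are smooth.
\item Let $\alpha_k\to1$ and let $u_k$ be critical for $E_{\alpha_k}$, with $E_{\alpha_k}(u_k)$ bounded. Along a subsequence, there are a finite set $S$ and a harmonic map $u_\infty:S^2\to M$ such that $u_k\to u_\infty$ in $C^1_{\rm loc}(S^2\setminus S)$. For each $p\in S$ there are $x_k\to p$ and $\lambda_k\to0$ such that $y\mapsto u_k(\exp_{x_k}\lambda_ky)$ converges in $C^1_{\rm loc}(\R^2)$ to a harmonic sphere read in a stereographic chart, called a bubble.
\item For fixed $\alpha$ there are maps $\psi\in C^\infty(S^2,\R^N)$, with $\|\psi\|_\infty$ arbitrarily small, such that
\[
F(u)=E_\alpha(u)+\int_{S^2}\psi\cdot u
\]
has only nondegenerate critical points, finitely many below each level. If $b'<b$ are regular values, then $\{F\leq b\}$ is obtained up to homotopy from $\{F\leq b'\}$ by attaching, for each critical point in between, a handle whose index is the Morse index of this point.
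\end{enumerate}
\end{theorem}

Fix $m\geq1$ and $\xi\in H^{m+2}(M)$. A \emph{sweepout} is a continuous map $\sigma:(D^m,\partial D^m)\to(X,M)$. The formula $(s,x)\mapsto\sigma(s)(x)$ defines a map $\hat\sigma$ from $\partial(D^m\times D^3)\simeq S^{m+2}$ to $M$, and we set
\[
\deg\sigma=\langle\xi,\hat\sigma_*[S^{m+2}]\rangle\in\Z_2 .
\]
The degree extends to a linear form on $H_m(X,M)$, see appendix \ref{appdegree}. The \emph{width} is
\[
W=\inf\{t>0:\ \deg \text{ does not vanish identically on } H_m(X^t,M)\}.
\]
When $M$ is a homotopy sphere we always take $m=n-2$ and $\xi\neq0$.

Min-max at the level $W$ gives a first minimal two-sphere, and one asks whether the topology of $X$ forces another. The difficulty is that a higher min-max value may be the energy of a bubble tree or of a branched cover built from the first sphere. For $n\geq4$, the results known to us rule this out by a pinching assumption. Moore \cite{Moore90} found $\binom{n+1}{3}$ minimal two-spheres for generic, sufficiently pinched metrics on $S^n$. Moore and Ream \cite{MR} proved Morse inequalities in the indices $n-2,\dots,2n-5$ for generic metrics with $1/2<K\leq1$, and more generally under a pointwise pinching between complex and real sectional curvatures. They expect bubbles and covers to interfere when the pinching is weakened. For arbitrary metrics, two closed branched minimal surfaces are obtained in \cite{High}, but their genus is not prescribed.

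Extend $g$ and the curvature tensor $R$ complex multilinearly. The manifold satisfies \emph{PIC1} if
\begin{equation}\label{pic}
R(Z,V,\bar Z,\bar V)>0\quad\text{for all independent $Z,V\in T_pM\otimes\C$ with } g(Z,Z)=g(Z,V)=0 .
\end{equation}
This means that $M\times\R$ has positive isotropic curvature. It is the hypothesis of Brendle's sphere theorem \cite{Brendle}, and it is called positive half-isotropic curvature in \cite{MR}. For $n=3$ it is equivalent to $\mathrm{Ric}>0$. It holds if the sectional curvature is pointwise strictly $1/4$-pinched. It also holds if the curvature operator is positive, hence on every closed hypersurface of $\R^{n+1}$ with positive principal curvatures. Our main result is the following.

\begin{theorem}\label{main}
Let $(M^n,g)$ be a closed connected manifold satisfying PIC1, with $n\geq3$.
\begin{enumerate}
\item $M$ contains at least two minimal two-spheres. If $M$ is simply connected, two of them have area less than $2W$.
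\item If $M$ is simply connected and no minimal two-sphere has area less than $W$, then at least $n-1$ minimal two-spheres have area in $[W,2W)$.
\end{enumerate}
\end{theorem}

We do not know whether the assumption on the areas in the second point always holds. The existence of a second minimal two-sphere for an arbitrary metric on $S^n$, $n\geq4$, is not settled here.

Condition \eqref{pic} implies $\mathrm{Ric}>0$, so $\pi_1(M)$ is finite, and the universal cover is a homotopy sphere (by \cite{MM} if $n\geq4$). Beyond this, the curvature only enters through an index estimate. From section \ref{secwidth} on, we therefore work under the following hypothesis.
\begin{quote}
\textbf{(H)} We have $m\geq1$, the class $\xi\in H^{m+2}(M)$ is non-zero on some map $S^{m+2}\to M$, and every harmonic sphere in $M$ has Morse index at least $m$.
\end{quote}

The crucial step is to arrange that all the spheres of an optimal sweepout share a small disc. Any two of them can then be glued along the boundary of this disc, with total energy less than $2W$. This plays the role of the catenoid estimate of Ketover, Marques and Neves \cite{KMN}, which is used in \cite{HK} to find the second sphere in dimension three. Pairs of slices of a sweepout also appear in Guth's work on cycles \cite{Guth}. We conclude with a Lusternik--Schnirelmann argument for the reversal of orientation, in the spirit of the theory of short closed geodesics \cite{BTZ}.

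\section{Second variation: index estimate and negative discs}

Let $u$ be a harmonic sphere. We write $Q_u$ for the second variation of $E$ at $u$ and $\ind(u)$ for its index. By \cite{MM}, the Hermitian extension of $Q_u$ to $u^*TM\otimes\C$ is
\begin{equation}\label{second}
Q_u(V)=4\int_{S^2}\big(|\nabla_{\bar z}V|^2-R(u_z,V,u_{\bar z},\bar V)\big)\,dx\,dy,\qquad z=x+iy .
\end{equation}
The next estimate is known \cite{MM,MR}, and we recall its short proof.

\begin{proposition}\label{index}
If $M$ satisfies PIC1, every harmonic sphere has index at least $n-2$.
\end{proposition}

\begin{proof}
The operator $\nabla_{\bar z}$ makes $\mathbf E=u^*TM\otimes\C$ a holomorphic bundle of degree zero. The holomorphic section $u_z\,dz$ spans a line subbundle $L$ with $\deg L\geq2$, which is isotropic because $u$ is conformal. Let $L^\perp\supset L$ be its orthogonal for the bilinear form $g$. Since $\mathbf E/L^\perp\simeq L^*$, we have $\deg L^\perp=\deg L$. The Riemann--Roch theorem gives
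\[
h^0(L^\perp)-h^0(L)\geq(\deg L+n-1)-(\deg L+1)=n-2 .
\]
By \eqref{pic} and \eqref{second}, $Q_u$ is negative definite on any complement of $H^0(L)$ in $H^0(L^\perp)$.
\end{proof}

Given $p\in S^2$ and a small $\lambda>0$, let $\chi_\lambda$ be equal to $0$ on $B_{\lambda^2}(p)$, to $1$ outside $B_\lambda(p)$, and to $\log(d(\cdot,p)/\lambda^2)/|\log\lambda|$ in between. Then
\begin{equation}\label{log}
\int_{S^2}|d\chi_\lambda|^2\leq\frac{C}{|\log\lambda|}.
\end{equation}

\begin{lemma}\label{cut}
If $\ind(u)\geq m$ and $S\subset S^2$ is finite, then $Q_u$ is negative definite on an $m$-dimensional space of smooth sections which vanish near $S$.
\end{lemma}

\begin{proof}
By \eqref{log}, smooth sections vanishing near $S$ are dense in $W^{1,2}$, and $Q_u$ is continuous on $W^{1,2}$.
\end{proof}

\begin{definition}
Let $u$ be a harmonic sphere of index $m$. A \emph{negative disc} at $u$ is a map
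\[
\Delta:D^m\to X,\qquad \Delta(s)=\Pi(u+s\cdot V),\qquad s\cdot V=\sum_{i=1}^m s_iV_i,
\]
where the $V_i$ are smooth sections of $u^*TM$, such that $E\circ\Delta$ has negative definite Hessian on $D^m$. A sweepout $\sigma$ \emph{closes} $\Delta$ if $\sigma(s)=\Delta(2s)$ for $|s|\leq1/2$ and $E(\sigma(s))<E(u)$ for all $s\neq0$.
\end{definition}

Any basis of a maximal negative space of $Q_u$ gives a negative disc after multiplication by a small constant.

\begin{remark}\label{covers}
Let $\varphi:S^2\to S^2$ be holomorphic or antiholomorphic, with $d\geq1$ sheets. Then $E(v\circ\varphi)=d\,E(v)$ for all $v\in X$, and hence $\ind(u\circ\varphi)\geq\ind(u)$. Suppose that both indices equal $m$ and that $\sigma$ closes a negative disc $\Delta$ at $u$. Then $s\mapsto\sigma(s)\circ\varphi$ closes the negative disc $s\mapsto\Delta(s)\circ\varphi$ at $u\circ\varphi$. Its degree is $d\deg\sigma$, because the cone over $\varphi$ induces a self-map of $\partial(D^m\times D^3)$ of degree $\pm d$.
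\end{remark}

\section{Contribution of the spheres of index $m$ to the width}\label{secwidth}

We now assume (H). Slicing a smooth map $S^{m+2}\to M$ by parallel two-spheres gives a sweepout, so that $W$ is finite. By corollary \ref{contract}, every compact family in $X^e$ can be deformed into $M$. Therefore
\begin{equation}\label{eW}
0<e\leq W<+\infty .
\end{equation}

\subsection{Compactness under an index bound}

The following statement combines the nonbubbling theorem and the center of mass identity of Moore and Ream \cite[theorem 1.4 and lemma 2.1]{MR}. We give the proof under (H).

\begin{proposition}\label{compact}
Let $\alpha_k\to1$ and let $u_k$ be a critical point of $E_{\alpha_k}$ of index at most $m$, with $E_{\alpha_k}(u_k)$ bounded. Then a subsequence converges in $C^1(S^2)$ to a harmonic map of index at most $m$.
\end{proposition}

\begin{proof}
We use the notation of theorem \ref{alpha}. Let $v_k\to v$ be the rescaled maps at a point of $S$, and let $V$ be a section along $v$ with compact support in $\R^2$. Put $q(t)=|d\,\Pi(v_k+tV)|^2$, computed in the rescaled metric. The second derivative of $E_{\alpha_k}$ along this variation is $\frac12\lambda_k^{2-2\alpha_k}$ times the integral of
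\[
\alpha_k(\lambda_k^2+q)^{\alpha_k-1}q''+\alpha_k(\alpha_k-1)(\lambda_k^2+q)^{\alpha_k-2}(q')^2\qquad\text{at }t=0 .
\]
We have $(q')^2\leq Cq$, and $dv\neq0$ almost everywhere. By dominated convergence this integral tends to $2Q_v(V)$. The same computation, with $1$ in place of $\lambda_k$, applies to sections along $u_\infty$ which vanish near $S$.

Lemma \ref{cut} thus provides $m$ negative directions at $u_k$ for each point of $S$, and $m$ more if $u_\infty$ is not constant. For large $k$ these groups of directions have disjoint supports. Since $m<2m$, either $S$ is empty, or $S=\{p\}$ and $u_\infty$ is constant.

Let us exclude the second case. Differentiating $E_\alpha$ along the conformal dilations of $S^2$ centered at $p$, we see that every critical point $u$ satisfies
\begin{equation}\label{balance}
\int_{S^2}h_\alpha(|du|^2)\,\langle x,p\rangle=0,\qquad\text{where } h_\alpha(t)=\int_0^t\tau(1+\tau)^{\alpha-2}\,d\tau .
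\end{equation}
For $1\leq\alpha\leq2$ we have $\max(0,t/2-1)\leq h_\alpha(t)\leq t^2/2$. Fix $r<\pi/2$ with $|B_r(p)|<e$. For $u=u_k$, the integral over $S^2\setminus B_r(p)$ tends to zero. Since the bubble has energy at least $e$, the integral over $B_r(p)$ is at least $(e-|B_r(p)|)\cos r-o(1)$. This contradicts \eqref{balance}.

Hence $S$ is empty, and the first paragraph shows that $\ind(u_\infty)\leq m$.
\end{proof}

\subsection{Optimal sweepouts}

The harmonic spheres of energy $W$ may be degenerate and need not be isolated. The next proposition shows that their negative discs still carry the degree.

\begin{proposition}\label{generation}
Suppose that, for each harmonic sphere $u$ of energy $W$ and index $m$, we are given a negative disc $\Delta_u$ at $u$ and a sweepout $\sigma_u$ which closes it. Then there is such a sphere $u$ with $\deg\sigma_u=1$.
\end{proposition}

\begin{proof}
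Let $K$ be the set of all $C^1$ limits of sequences as in proposition \ref{compact} with $E_{\alpha_k}(u_k)\to W$. A diagonal argument shows that $K$ is compact in $C^1$. By (H), it consists of harmonic spheres of energy $W$ and index exactly $m$.

For $u\in K$, write $\Delta_u(s)=\Pi(u+s\cdot V)$ and set $\Delta_{u,v}(s)=\Pi(v+s\cdot V)$. If $v$ lies in a small $C^1$ neighborhood $\mathcal N_u$ of $u$, if $\eta>0$ is small and if $1<\alpha\leq1+\eta$, then
\begin{itemize}
\item[(a)] the Hessian of $E_\alpha\circ\Delta_{u,v}$ is less than $-\eta\,\mathrm{Id}$ on $D^m$;
\item[(b)] $E_\alpha\circ\Delta_{u,v}<W-2\eta$ on $\partial D^m$;
\item[(c)] $E\circ\Delta_{u,(1-t)u+tv}<W$ on $\partial D^m$ for all $t\in[0,1]$.
\end{itemize}
Cover $K$ by $\mathcal N_{u_1},\dots,\mathcal N_{u_l}$ and choose a common $\eta<W/2$. By the definition of $K$ we may decrease $\eta$ so that, for $1<\alpha\leq1+\eta$, these neighborhoods contain every critical point of $E_\alpha$ with index at most $m$ and $|E_\alpha-W|\leq2\eta$.

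Let $z$ be a relative $m$-cycle of $(X^{W+\eta},M)$ of degree one. By lemma \ref{mollify} we may assume that its support is compact in $C^\infty(S^2,M)$. Fix $\alpha\leq1+\eta$ so close to $1$ that $E_\alpha<W+\eta$ on this support. Let $\mathcal U$ be the set of $v\in W^{1,2\alpha}(S^2,M)$ which satisfy (a), (b) and (c) for some $u\in\{u_1,\dots,u_l\}$. This set is open.

Let $F$ be as in theorem \ref{alpha}. If $\psi$ is small enough, every critical point of $F$ with index $m$ and $|F-W|\leq2\eta$ belongs to $\mathcal U$. Indeed, a sequence of such points with $\psi\to0$ is a Palais--Smale sequence for $E_\alpha$. A subsequence converges in $W^{1,2\alpha}$ to a critical point of $E_\alpha$ with $|E_\alpha-W|\leq2\eta$. Its index is at most $m$ because $E_\alpha$ is $C^2$, so it lies in $\mathcal U$.

We also take $\psi$ so small that $|F-E_\alpha|<\eta/2$, that $F<W+\eta$ on the support of $z$, and that $F\circ\Delta_{u_i,v}$ has negative definite Hessian whenever (a) holds. Choose regular values
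\[
b'\in(W-\eta,W-\eta/2),\qquad b\in(W+\eta,W+2\eta).
\]
Then $M\subset\{F\leq b'\}\subset X^W$.

Through each critical point $v$ of $F$ with index $m$ and $b'<F(v)<b$ passes a disc $\Delta_{u_i,v}$ satisfying (a), (b) and (c). It has its maximum at $v$, where it is tangent to a maximal negative space, so it generates the local homology of $F$ at $v$. Its boundary lies in $\{F\leq b'\}$ by (b). By induction on the critical values, using the exact sequence of a triple, these discs generate $H_m(\{F\leq b\},\{F\leq b'\})$.

By (c), the discs $\Delta_{u_i,v}$ and $\Delta_{u_i}$ have the same class in $H_m(X,X^W)$, which is also the class of $\sigma_{u_i}$. Hence there are $n_i\in\Z_2$ such that $[z]-\sum n_i[\sigma_{u_i}]\in H_m(X,M)$ comes from $H_m(X^W,M)$. A cycle in $X^W$ lies in $X^t$ for some $t<W$, so it has degree zero. We conclude that $\sum n_i\deg\sigma_{u_i}=\deg z=1$.
\end{proof}

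At the lowest energy, negative discs can always be closed. The parity statement below will exclude projective planes. In the generic setting, $\Z_2$ coefficients are used for the same purpose in \cite{MR}.

\begin{lemma}\label{close}
Let $u$ be a harmonic sphere of energy $e$ and index $m$. Every negative disc at $u$ is closed by some sweepout. If $u$ is even, some negative disc at $u$ is closed by a sweepout of degree zero.
\end{lemma}

\begin{proof}
The boundary of a negative disc $\Delta$ is a compact subset of $X^e$. We define $\sigma$ on $\{1/2\leq|s|\leq1\}$ by following the homotopy of corollary \ref{contract} along each ray.

Suppose that $u$ is even. The sum of the negative eigenspaces of the Jacobi operator is invariant under $x\mapsto-x$, so it has a basis of even and odd sections. The corresponding disc satisfies $\Delta(Js)(-x)=\Delta(s)(x)$, where $J$ is a diagonal matrix with entries $\pm1$. The homotopy commutes with $O(3)$, so $\sigma$ satisfies the same identity. Thus $\hat\sigma$ is invariant under the involution $(s,x)\mapsto(Js,-x)$ of $\partial(D^m\times D^3)$. This involution exchanges the two halves $\{x_1\geq0\}$ and $\{x_1\leq0\}$, and hence $\hat\sigma_*[S^{m+2}]=0$ modulo $2$.
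\end{proof}

\section{Multiplicity of minimal two-spheres}

We first treat the case where the width is a lower bound for the area.

\begin{theorem}\label{many}
Assume (H), and assume that every minimal two-sphere has area at least $W$. If only finitely many of them have area less than $2W$, then their areas take at least $m+1$ values.
\end{theorem}

Under these assumptions every harmonic sphere has energy at least $W$, so that $e=W$ by \eqref{eW}. Let $H_+$ and $H_-$ be the closed upper and lower hemispheres of $S^2$, and let $\rho$ be the reflection which exchanges them. Consider the disc bundle
\[
B=\{(v,s)\in S^m\times\R^{m+1}: s\perp v,\ |s|\leq2\},
\]
with the free involution $\tau(v,s)=(-v,s)$. A continuous map $\Phi:(B,\partial B)\to(X,M)$ is called \emph{symmetric} if $\Phi(-v,s)=\Phi(v,s)\circ\rho$. Theorem \ref{many} will be deduced from the following construction.

\begin{proposition}\label{double}
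Assume (H) and $e=W$. There is a symmetric map $\Phi$ such that $\max_B E\circ\Phi<2W$ and such that each $\Phi(v,\cdot)$ is a sweepout of degree one.
\end{proposition}

We need one preliminary result.

\begin{lemma}\label{common}
Assume (H) and $e=W$. There is a continuous map $f:S^m\to X$ such that
\begin{enumerate}
\item the class of $f$ in $H_m(X,M)$ has degree one;
\item $E(f(y))\leq W$ for all $y\in S^m$;
\item the restriction of $f(y)$ to $H_-$ is non-constant and independent of $y$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $p\in S^2$. By lemmas \ref{cut} and \ref{close}, each harmonic sphere of energy $W$ and index $m$ has a negative disc whose sections vanish near $p$, and this disc can be closed. Proposition \ref{generation} gives such a sphere $u$ whose sweepout $\sigma$ has degree one.

On $\{|s|\geq1/4\}$ the energy of $\sigma$ is bounded away from $W$. We reparametrize $\sigma$ so that it takes values in $M$ near $\partial D^m$, mollify it in $(s,x)$ over this region, and project onto $M$. We may thus assume that $(s,x)\mapsto\sigma(s)(x)$ is smooth, and that for some $r,\delta>0$,
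\begin{align*}
&E(\sigma(s))\leq W\ \text{ and }\ \sigma(s)=u\text{ on }B_r(p) &&\text{if }|s|\leq1/4,\\
&E(\sigma(s))\leq W-\delta &&\text{if }|s|\geq1/4 .
\end{align*}

Let $\lambda<r$ and let $\chi=\chi_\lambda$ be as in \eqref{log}. Let $\kappa:S^2\to\overline{B_\lambda(p)}$ be the identity on $B_\lambda(p)$ and be equal to $p$ outside $B_{2\lambda}(p)$, with Lipschitz constant bounded independently of $\lambda$. For $s\in D^m$ we define
\[
f_1(s)(x)=\sigma\big(\chi(x)s\big)(x),\qquad f_2(s)(x)=\sigma\big(\chi(x)s\big)(\kappa(x)).
\]
These two maps agree when $|s|=1$. This is clear on $B_\lambda(p)$, and outside this ball both equal the constant $\sigma(s)$. They therefore define a continuous map $f$ from $D^m\cup_{\partial D^m}D^m=S^m$ to $X$, and $f(y)=u$ on $B_{\lambda^2}(p)$ for all $y$.

If $|s|\leq1/4$, then $f_1(s)=\sigma(s)$. For all $s$, estimate \eqref{log} gives
\[
E(f_1(s))\leq E(\sigma(s))+\frac{C}{|\log\lambda|},\qquad E(f_2(s))\leq\frac{C}{|\log\lambda|}.
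\]
The second point follows for small $\lambda$.

To compute the degree, we deform $\chi$ linearly to $1$, and then deform $\kappa$ to the constant $p$. The maps $f_1$ and $f_2$ agree on $\partial D^m$ throughout. At the end $f_1=\sigma$ and $f_2$ takes values in $M$, so $[f]=[\sigma]$ in $H_m(X,M)$.

Finally we precompose every $f(y)$ with a M\"obius transformation sending $H_-$ onto $\overline{B_{\lambda^2}(p)}$. This changes neither the energy nor the degree.
\end{proof}

\begin{proof}[Proof of proposition \ref{double}]
Let $f$ be given by lemma \ref{common} and let $\gamma>0$ be the energy of $f(y)$ on $H_-$. For $y,y'\in S^m$ we set
\[
G(y,y')=\begin{cases}f(y)&\text{on }H_+,\\ f(y')\circ\rho&\text{on }H_-.\end{cases}
\]
The two definitions agree on the equator, so $G$ is continuous from $S^m\times S^m$ to $X$. Moreover
\begin{equation}\label{gain}
G(y',y)=G(y,y')\circ\rho,\qquad E(G(y,y'))\leq2W-2\gamma .
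\end{equation}

The diagonal can be contracted without increasing the energy. Identify $H_+$ conformally with the unit disc, and let $\pi:S^2\to H_+$ be the identity on $H_+$ and $\rho$ on $H_-$. For $t\in[0,1]$ put
\[
G_t(y)(x)=f(y)\big(t\,\pi(x)\big).
\]
This map depends continuously on $(t,y)$ in $X$ and is invariant under $\rho$. Its energy is twice that of $f(y)$ on the disc of radius $t$, hence at most $2W-2\gamma$. We have $G_1(y)=G(y,y)$, and $G_0(y)$ is constant.

For $(v,s)\in B$ with $|s|\leq1$, let $y_\pm=s\pm\sqrt{1-|s|^2}\,v\in S^m$. We define
\[
\Phi(v,s)=\begin{cases}G(y_+,y_-)&\text{if }|s|\leq1,\\ G_{2-|s|}(s/|s|)&\text{if }1\leq|s|\leq2.\end{cases}
\]
By \eqref{gain}, $\Phi$ is symmetric and $E\circ\Phi\leq2W-2\gamma$. It remains to establish the following.

\medskip
\noindent\textbf{Claim:} \emph{For each $v$, the sweepout $\Phi(v,\cdot)$ has degree one.}
\end{proof}

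\begin{proof}[Proof of the claim]
Let $\Psi$ be the sweepout equal to $G(y_-,y_-)$ for $|s|\leq1$ and to $\Phi(v,\cdot)$ for $|s|\geq1$. All its values have the form $G_t(y)$. Scaling $t$ to zero deforms $\Psi$ into $M$, so $[\Psi]=0$ in $H_m(X,M)$.

In the sum $\Phi(v,\cdot)+\Psi$ the two collars cancel. What remains is the cycle $y\mapsto G(y,\phi(y))$, where $\phi$ folds $S^m$ onto the hemisphere $\{\langle y,v\rangle\leq0\}$. Since $\phi$ is homotopic to a constant $y_0$, the sweepout $\Phi(v,\cdot)$ has the same degree as $G(\cdot,y_0)$.

Both $G(\cdot,y_0)$ and $f$ define maps $S^m\times S^2\to M$. These maps coincide on $S^m\times H_+$, and on $S^m\times H_-$ they do not depend on $y$. The sum of the two $(m+2)$-cycles therefore factors through the two-sphere $H_-\cup_{\partial}H_-$, so it vanishes in $H_{m+2}(M)$. By \eqref{absolute}, $G(\cdot,y_0)$ has the same degree as $f$.
\end{proof}

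\begin{proof}[Proof of theorem \ref{many}]
Let $\Sigma_1,\dots,\Sigma_l$ be the minimal two-spheres of area less than $2W$, and let $c_1<\dots<c_k$ be the values of their areas. We have $k\geq1$ by \eqref{eW}. Suppose that $k\leq m$.

By theorem \ref{factor} and the lower bound on the areas, a harmonic sphere of energy less than $2W$ is a conformal or anticonformal reparametrization of some $u_{\Sigma_j}$ which is injective outside a null set. In particular its energy is one of the $c_i$. Each such $u_{\Sigma_j}$ defines a non-zero current, and there are finitely many of them. Hence there is a smooth two-form $\beta$ on $M$ such that
\[
\Theta(u)=\int_{S^2}u^*\beta
\]
is non-zero on every harmonic sphere of energy less than $2W$. The function $\Theta$ is continuous for $W^{1,2}$ convergence and invariant under M\"obius transformations, and $\Theta(u\circ\rho)=-\Theta(u)$.

Let $\Phi$ be given by proposition \ref{double}. By lemma \ref{mollify} we may assume that it is continuous into $C^\infty(S^2,M)$, with $E\circ\Phi\leq b$ for some $b\in[e,2e)$. Let $\T$ be the deformation of proposition \ref{flow}, and put $\varepsilon=\varepsilon_0/2$, with $\varepsilon_0$ as in lemma \ref{mollify}. The second point of proposition \ref{flow} gives $\eta>0$, and then $\eta'>0$, such that every smooth $u$ with $\varepsilon\leq E(u)\leq b$ satisfies
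\begin{align}
E(\T u)&\leq E(u)-2\eta&&\text{if }\Theta(u)=0,\label{drop1}\\
E(\T u)&\leq E(u)-\eta'&&\text{if }|E(u)-c_i|\geq\eta\text{ for }i=1,\dots,k.\label{drop2}
\end{align}
We choose $\eta$ so small that the intervals $[c_i-\eta,c_i+\eta]$ are disjoint and lie above $\varepsilon$, and we set $c_0=\varepsilon-\eta$. Fix an integer $L>b/\eta'$ and define symmetric maps by
\[
\Phi_k=\T^L\circ\Phi,\qquad \Phi_{i-1}=\T^{L+1}\circ\Phi_i\quad(i=k,\dots,1).
\]
The set
\[
Z=\{q\in B:\ \Theta(\Phi_1(q))=\dots=\Theta(\Phi_k(q))=0\}
\]
is closed, is invariant under $\tau$ and contains $\partial B$. By \eqref{drop2} we have $E\circ\Phi_k\leq c_k+\eta$. If $q\in Z$ and $E(\Phi_i(q))\leq c_i+\eta$, then $E(\T\Phi_i(q))\leq c_i-\eta$ by \eqref{drop1}, and so $E(\Phi_{i-1}(q))\leq c_{i-1}+\eta$ by \eqref{drop2}. It follows that $E\circ\Phi_0\leq\varepsilon$ on $Z$.

Let $\zeta:\R\to[0,1]$ be continuous, equal to $1$ on $(-\infty,3\varepsilon/2]$ and supported in $(-\infty,\varepsilon_0)$. We apply to $\Phi_0(q)$ the contraction of lemma \ref{mollify} up to the time $\zeta(E(\Phi_0(q)))$. This gives a map $\Phi'$, homotopic to $\Phi$ through symmetric maps, which takes values in $M$ on the open neighborhood $A=\{E\circ\Phi_0<3\varepsilon/2\}$ of $Z$.

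We now pass to the quotient $P=B/\tau$, which is an $m$-disc bundle over $\R P^m$. Let $w\in H^1(P)$ be the class of the double cover $B\to P$. It is the pull-back of the generator of $H^1(\R P^m)$. A symmetric map defines a map to $M$ on the sphere bundle of $(B\times\R^3)/(\tau,\rho)$. By appendix \ref{appdegree} we obtain a class
\[
\theta=\theta(\Phi)=\theta(\Phi')\in H^m(P,\partial P).
\]
It is non-zero on each fiber by proposition \ref{double}. It is therefore the Thom class of $P$, and since $k\leq m$,
\begin{equation}\label{cup}
\theta\smile w^k\neq0\quad\text{in }H^{m+k}(P,\partial P).
\end{equation}

On the other hand, $\theta$ comes from $H^m(P,A/\tau)$, because $\Phi'(A)\subset M$. The map $(\Theta\circ\Phi_1,\dots,\Theta\circ\Phi_k):B\setminus Z\to\R^k\setminus\{0\}$ is odd, so the restriction of $w$ to $(B\setminus Z)/\tau$ is pulled back from $\R P^{k-1}$. Hence $w^k$ comes from $H^k(P,(B\setminus Z)/\tau)$. The open sets $A/\tau$ and $(B\setminus Z)/\tau$ cover $P$, so $\theta\smile w^k=0$. This contradicts \eqref{cup}.
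\end{proof}

Without the assumption on the areas, the width could a priori be realized by a multiple cover of a smaller sphere. Proposition \ref{generation} shows that this cannot happen if that sphere is the only one.

\begin{theorem}\label{two}
Assume (H). The set of minimal two-spheres of area less than $2W$ is not empty, and it is not a single orbit of a finite group of isometries of $M$. In particular it has at least two elements.
\end{theorem}

\begin{proof}
Call this set $\mathcal S$. It is not empty by \eqref{eW}. Suppose that it is a single finite orbit. Then $|\Sigma|$ and $E(u_\Sigma)$ do not depend on $\Sigma\in\mathcal S$. Every harmonic sphere of energy less than $2W$ has the form $u_\Sigma\circ\varphi$ with $\Sigma\in\mathcal S$, so $E(u_\Sigma)=e$.

For each $\Sigma\in\mathcal S$ with $\ind(u_\Sigma)=m$, lemma \ref{close} gives a negative disc at $u_\Sigma$ and a sweepout $\sigma_\Sigma$ which closes it. If $u_\Sigma$ is even, we choose them with $\deg\sigma_\Sigma=0$.

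Let $u=u_\Sigma\circ\varphi$ be a harmonic sphere of energy $W$ and index $m$, where $\varphi$ has $d$ sheets. By (H) and remark \ref{covers} we have $\ind(u_\Sigma)=m$. By the same remark, $\sigma_u(s)=\sigma_\Sigma(s)\circ\varphi$ closes a negative disc at $u$ and has degree $d\deg\sigma_\Sigma$. Proposition \ref{generation}, applied to these choices, gives $\Sigma\in\mathcal S$ with $\deg\sigma_\Sigma=1$.

Since $\max E\circ\sigma_\Sigma=e$, we get $W\leq e$, and hence $W=e$. Moreover $u_\Sigma$ is not even, so $|\Sigma|=e=W$. Thus every element of $\mathcal S$ has area exactly $W$. Theorem \ref{many} then applies and yields $m+1\geq2$ distinct areas in $\mathcal S$, a contradiction.
\end{proof}

\begin{proof}[Proof of theorem \ref{main}]
By proposition \ref{index}, the universal cover $\widetilde M$ satisfies (H) with $m=n-2$. When $M$ is simply connected, the two points follow from theorems \ref{two} and \ref{many}.

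In general, $M$ contains the projection $\Sigma$ of a minimal two-sphere of $\widetilde M$. Suppose that it contains no other. By theorem \ref{factor}, every harmonic sphere of $\widetilde M$ then has the form $\tilde u\circ\varphi$, where $\tilde u$ is a lift of $u_\Sigma$. The minimal two-spheres of $\widetilde M$ thus form a single orbit of the finite group of deck transformations, contrary to theorem \ref{two}.
\end{proof}

\appendix
\section{Annexes}

\subsection{The degree of a family of spheres}\label{appdegree}

Let $(P,Q)$ be a pair of spaces and let $\mathbf V\to P$ be a Euclidean bundle of rank three, with ball bundle $D(\mathbf V)$ and sphere bundle $S(\mathbf V)$. Let $\Phi:S(\mathbf V)\to M$ be continuous and constant on each fiber over $Q$. We extend it to $Y=S(\mathbf V)\cup D(\mathbf V)|_Q$ by the same constants. The class $\theta(\Phi)$ is the image of $\xi$ under
\[
H^{m+2}(M)\xrightarrow{\ \Phi^*\ }H^{m+2}(Y)\xrightarrow{\ \delta\ }H^{m+3}(D(\mathbf V),Y)\simeq H^m(P,Q),
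\]
where the last identification is the Thom isomorphism. This class is invariant under homotopies through maps of the same kind. It is also natural with respect to maps of pairs, and in particular with respect to replacing $Q$ by a subset.

Applied to the evaluation map $X\times S^2\to M$, the construction gives a class in $H^m(X,M)$. We denote by $\deg$ the associated linear form on $H_m(X,M)$. For $(P,Q)=(D^m,\partial D^m)$ we have $Y=\partial(D^m\times D^3)$, and we recover the degree of a sweepout. For $(P,Q)=(S^m,\emptyset)$ and $f:S^m\to X$, we get
\begin{equation}\label{absolute}
\deg[f]=\langle\xi,\hat f_*[S^m\times S^2]\rangle,\qquad\text{where }\hat f(y,x)=f(y)(x).
\end{equation}

\subsection{Deformation results}

We call a homotopy on a subset of $X$ \emph{admissible} if it starts at the inclusion, fixes the constant maps and commutes with the action of $O(3)$ by precomposition.

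\begin{lemma}\label{mollify}\mbox{}
\begin{enumerate}
\item On a compact $O(3)$-invariant subset of $X$ there is an admissible homotopy which changes the energy by an arbitrarily small amount and ends with a continuous map into $C^\infty(S^2,M)$.
\item There are $\varepsilon_0\in(0,e)$ and an admissible homotopy $X^{\varepsilon_0}\times[0,1]\to X^e$ which ends in $M$.
\end{enumerate}
\end{lemma}

\begin{proof}
For the first point, apply the linear heat semigroup of $S^2$ for a short time and compose with $\Pi$.

For the second, let $u_r(x)$ be the mean of $u$ on $B_r(x)$ for $0<r\leq\pi$, and let $u_0=u$. The Poincar\'e inequality gives $\operatorname{dist}(u_r(x),M)^2\leq CE(u)$, with $C$ independent of $r$. The averaging operator is a contraction of $L^2$ which commutes with the Laplacian, so it does not increase $E$. If $\varepsilon_0$ is small, then $t\mapsto\Pi(u_{\pi t})$ is well defined, has energy at most $4E(u)<e$, and is constant at $t=1$.
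\end{proof}

Below the level $2e$, the harmonic map heat flow becomes a genuine deformation once the maps are recentered.

\begin{proposition}\label{flow}
Let $e\leq b<2e$ and $\mathcal Y=\{u\in C^\infty(S^2,M):E(u)\leq b\}$. There is a continuous map $\T:\mathcal Y\to\mathcal Y$ with the following properties.
\begin{enumerate}
\item $\T$ is the end of an admissible homotopy along which $E$ does not increase.
\item Suppose that $E(u_k)\to c>0$ and $E(u_k)-E(\T u_k)\to0$. Then there are M\"obius transformations $\varphi_k$ such that a subsequence of $u_k\circ\varphi_k$ converges strongly in $W^{1,2}$ to a harmonic sphere of energy $c$.
\end{enumerate}
\end{proposition}

\begin{proof}
For $a$ in the open unit ball of $\R^3$, let $T_a$ be the M\"obius transformation of $S^2$ induced by the hyperbolic translation from $0$ to $a$. If $u$ is not constant, the measure $|du|^2dA$ has no atoms. Its conformal barycenter $a(u)$ depends continuously and $O(3)$-equivariantly on $u$ \cite{DE}, and the energy measure of $u\circ T_{a(u)}$ has center of mass zero. Choose a continuous function $\vartheta$ with values in $[0,1]$, equal to $0$ on $[0,e/4]$ and to $1$ on $[e/2,+\infty)$. Set
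\[
u^\flat=u\circ T_{\vartheta(E(u))\,a(u)},
\]
and $u^\flat=u$ if $u$ is constant. Scaling $a(u)$ gives an admissible homotopy from $u$ to $u^\flat$ with constant energy.

Let $r<\pi/2$, and let $\mu$ be the energy of $u^\flat$ on a ball of radius $r$. If $E(u)\geq e/2$, the vanishing of the center of mass gives $\mu\cos r\leq b-\mu$. Otherwise $\mu\leq e/2$. In both cases $\mu\leq b/(1+\cos r)$, and we fix $r$ so small that this bound is less than $e$.

Let $u(t)$ be the maximal smooth solution of the harmonic map heat flow starting from $u^\flat$. We use two results of Struwe \cite{Struwe}. First, the energy of $u(t)$ on $B_{r/2}(x)$ exceeds that of $u(0)$ on $B_r(x)$ by at most $Cbt/r^2$. So there are $t_0>0$ and $e'<e$, independent of $u$, such that
\begin{equation}\label{local}
E\big(u(t);B_{r/2}(x)\big)\leq e'\qquad\text{for all }x\in S^2,
\end{equation}
as long as $t\leq t_0$ and the solution exists. Second, a harmonic sphere bubbles off at the first singular time. Such a bubble has energy at least $e$, so \eqref{local} shows that the solution is smooth on $[0,t_0]$. It therefore depends continuously on $u$ in $C^\infty$. We set $\T u=u(t_0)$, and the first point follows.

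In the situation of the second point, we have $\int_0^{t_0}\|\partial_tu_k\|_{L^2}^2\,dt\to0$. Choose $t_k\in[0,t_0]$ such that the tension field of $u_k(t_k)$ tends to zero in $L^2$. For such a sequence, either a harmonic sphere bubbles off or a subsequence converges strongly in $W^{1,2}$ to a harmonic map \cite{Struwe,DT}. The first case is excluded by \eqref{local}, and the limit $v$ has energy $c$. Since $u_k^\flat-u_k(t_k)\to0$ in $L^2$ and $E(u_k^\flat)\to E(v)$, we also have $u_k^\flat\to v$ strongly in $W^{1,2}$.
\end{proof}

\begin{corollary}\label{contract}
If $K\subset X^e$ is compact, there is an admissible homotopy of the $O(3)$-orbit of $K$ which stays in $X^e$ and ends in $M$.
\end{corollary}

\begin{proof}
After the first homotopy of lemma \ref{mollify}, the maps are smooth and have energy at most some $c<e$. No harmonic sphere has energy in $[\varepsilon_0/2,c]$. By proposition \ref{flow}, $\T$ lowers the energy by a uniform amount in this range. Finitely many iterations of $\T$ thus bring the family into $X^{\varepsilon_0}$, where the second homotopy of lemma \ref{mollify} applies.
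\end{proof}

\end{document}
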